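\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{times}
\usepackage[paper=a4paper, top=2.5cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\qed{\hfill $\square$ \bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Concentration of log-concave measures in an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the tail of any norm of a log-concave random vector is controlled, up to universal constants, by its median and by the tails of one-dimensional marginals. This proves Lata\l a's conjecture on weak and strong moments, which is Paouris' inequality for an arbitrary norm. We also prove the generalized dual Sudakov minoration conjectured by Mendelson, E.~Milman and Paouris. Both results follow from one sharp inequality for the measures of the translates of a convex set, obtained by conditioning on the sum of two independent copies of the vector.
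\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\RR^n$ with a log-concave density, and let $X$ be a random vector with law $\mu$. This notation is fixed throughout the paper. Our aim is to estimate the distribution of $\|X\|$, where $\|\cdot\|$ is any seminorm on $\RR^n$, using only its typical value and the behavior of linear functionals of $X$.

\medskip
We write $t\cdot x$ for the scalar product, $|\cdot|$ for the Euclidean norm and $B^n$ for its unit ball. Put $\|t\|_*=\sup\{t\cdot x\,;\,\|x\|\le 1\}$. The {\it weak moments} of $X$ are the numbers
$$ \sigma_p=\sup_{\|t\|_*\le 1}\left(\EE|t\cdot X|^p\right)^{1/p}\qquad\qquad(p\ge 1). $$

\begin{theorem}\label{thm_main}
For any seminorm on $\RR^n$ and any $r,u>0$,
\begin{equation}\label{eq_tail}
\PP\left(\|X\|\le r\right)\cdot\PP\left(\|X\|\ge 5r+2u\right)\ \le\ \sup_{\|t\|_*\le 1}\PP\left(t\cdot X\ge u\right).
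\end{equation}
Moreover, for any $p\ge 1$,
\begin{equation}\label{eq_moments}
\left(\EE\|X\|^p\right)^{1/p}\ \le\ 10\,\EE\|X\|+4\,\sigma_p .
\end{equation}
\end{theorem}

Each of $\EE\|X\|$ and $\sigma_p$ is at most the left-hand side of (\ref{eq_moments}). Hence the theorem determines all moments of $\|X\|$ up to a universal factor. Inequality (\ref{eq_moments}), with unspecified universal constants, was conjectured by Lata\l a \cite{L11,L17} as a weaker form of a conjecture of Lata\l a and Wojtaszczyk \cite{LW}.

\medskip
The question behind these conjectures is how much of the concentration theory for product measures \cite{T95,T96} survives when independence is replaced by log-concavity. Klartag \cite{K} obtained dimension-free Gaussian concentration for log-concave measures on the cube whose potential has bounded pure second derivatives. For general log-concave measures, the Euclidean theory was recently transformed by the proof of the Kannan--Lov\'asz--Simonovits conjecture, see \cite{BKL,BK}, and by a preprint on the logarithmic Sobolev inequality in the subgaussian case \cite{OAI}. These results see a norm only through its Lipschitz constant. For example, the first of them yields $(\EE\|X\|^p)^{1/p}\le \EE\|X\|+Cp\,\sigma_2$, and $p\,\sigma_2$ may be much larger than $\sigma_p$.

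For the Euclidean norm, (\ref{eq_moments}) is, up to the constants, the theorem of Paouris \cite{P} in the form given in \cite{ALLOPT}. Lata\l a and Strzelecka \cite{LS} extended it to subspaces of $\ell_q$, with constants proportional to $q$. For arbitrary norms it was known for special measures, such as symmetric product measures and uniform measures on $\ell_q^n$-balls \cite{LW}. Lata\l a and Nayar \cite{LN} proved the general bound $C\sqrt{(n+p)/p}\cdot\sigma_p$. None of these results is used below.

\medskip
Consider the Euclidean case, with $X$ isotropic. The choice $r=2\sqrt n$ in (\ref{eq_tail}) gives
$$ \PP\left(|X|\ge 10\sqrt n+2u\right)\le\frac43\,\sup_{|t|=1}\PP(t\cdot X\ge u)\le Ce^{-cu}, $$
so we obtain a new and short proof of Paouris' theorem. When $r$ is small, (\ref{eq_tail}) is a small-ball estimate. Regularity of the marginals cannot substitute for log-concavity. Indeed, if $g$ is a standard Gaussian variable and $G$ is an independent standard Gaussian vector in $\RR^n$, then $gG$ has subexponential marginals, while the $p$-th moment of $|gG|$ is at least $c\sqrt{np}$.

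\medskip
By a {\it symmetric convex set} we mean a closed, convex $K\subseteq\RR^n$ with $K=-K$. It may be unbounded. The source of Theorem \ref{thm_main} is the following inequality.

\begin{theorem}\label{thm_translates}
Let $K$ be a symmetric convex set with $\mu(K)>0$, and let $b\in K$ be the barycenter of the restriction of $\mu$ to $K$. Then
\begin{equation}\label{eq_translates}
\int_{\RR^n}\frac{d\mu(x)}{\mu\left(\frac{x+b}{2}+2K\right)}\ \le\ \frac1{\mu(K)}.
\end{equation}
\end{theorem}

If $\mu$ is even then $b=0$. The inequality is sharp in every dimension, see Remark \ref{rem_sharp}. It says that a small convex set, translated halfway towards a $\mu$-random point and doubled, rarely loses much of its measure.

Write $N(A,K)$ for the least number of translates of $K$ that cover $A$. For $p\ge 1$, the centroid body $Z_p$ of $\mu$ is the convex body with support function
$$ |t|_p=\left(\EE|t\cdot X|^p\right)^{1/p}. $$

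\begin{corollary}\label{cor_dual}
Assume that $\mu$ is even. Then for any symmetric convex set $K$ and any $p\ge1$,
$$ N(Z_p,16K)\le e^p/\mu(K). $$
In particular, if $B$ is the unit ball of a norm $\|\cdot\|$, then $N\left(Z_p,\,32\,\EE\|X\|\cdot B\right)\le 2e^p$.
\end{corollary}

The last assertion is the generalized dual Sudakov minoration. Mendelson, E.~Milman and Paouris \cite{MMP} conjectured it, and proved it for ellipsoids and, up to logarithmic factors in the dimension, for cubes.

\medskip
Our proof starts from two independent copies $X,X'$. Given their sum, their difference has an even, log-concave law, to which Anderson's inequality \cite{A} applies. Thus a pair made of a remote point and a point of $K$ may be exchanged, at no cost in probability, for a pair of nearby points with the same midpoint. Two independent points can be both remote and close to each other only if some remote translate of $2K$ has large measure, and a linear functional detects such a translate. The passage to the sum and the difference, followed by Anderson's inequality, appears for the Gaussian measure in Schechtman, Schlumprecht and Zinn \cite{SSZ}. A related rotation argument for log-concave measures, going back to Brascamp and Lieb, is discussed in \cite{CLR}.

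The same exchange may be carried out by transportation of measure. Denote
$$ \Lambda(t)=\log\EE e^{t\cdot X},\qquad\qquad \Lambda^*(a)=\sup_{t\in\RR^n}\left[t\cdot a-\Lambda(t)\right], $$
and let $D(\nu\,\|\,\mu)$ be the relative entropy.

\begin{theorem}\label{thm_transport}
Assume that $\mu$ is even. Let $\nu$ be a probability measure with a finite second moment and $D(\nu\,\|\,\mu)<\infty$. Then there is a Borel map $T:\RR^n\to\RR^n$ such that
\begin{equation}\label{eq_cost}
\int\Lambda^*\left(\frac{x-T(x)}{2}\right)d\nu(x)\le D(\nu\,\|\,\mu),
\end{equation}
and such that for every convex function $\vphi:\RR^n\to\RR$,
\begin{equation}\label{eq_order}
\int\vphi\left(\frac{T(x)}{4}\right)d\nu(x)\le\int\vphi\,d\mu .
\end{equation}
\end{theorem}

This is a transportation-cost inequality of the barycentric type studied in \cite{GRST}, which originates in the work of Marton \cite{M}. The cost function $\Lambda^*$ is the largest possible up to scaling \cite{LW}, and one map $T$ serves for all norms.

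\medskip
Some stronger conjectures are not settled here. We do not obtain (\ref{eq_moments}) with coefficient one in front of $\EE\|X\|$, nor the infimum convolution conjecture of \cite{LW}, which concerns non-convex sets as well. For the primal Sudakov minoration conjecture \cite{L14}, recently proved for unconditional vectors in \cite{BMM}, we obtain only the partial results at the end of Section \ref{sec_cover}.

\medskip
The letters $c,C,C_0,C_1,\ldots$ denote positive universal constants, and we use the conventions $1/0=\infty$ and $0\cdot\infty=0$. Convex functions with values in $[0,\infty]$ are taken to be lower semi-continuous, so that Jensen's inequality applies to them. We recall that a log-concave density is bounded and decays exponentially, and that by Pr\'ekopa's theorem \cite{Pr} the convolution of two log-concave functions is log-concave.

\section{Two independent copies}

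In this section we prove a functional form of Theorem \ref{thm_translates} and deduce Theorem \ref{thm_main}. Let $\vphi:\RR^n\to[0,\infty]$ be an even, convex function, finite on a set of positive $\mu$-measure. Set
\begin{equation}\label{eq_notation}
m=\int e^{-\vphi}\,d\mu,\qquad b=\frac1m\int x\,e^{-\vphi(x)}\,d\mu(x),\qquad F(y)=\int e^{-\vphi\left(\frac{x-y}{2}\right)}\,d\mu(x).
\end{equation}

\begin{proposition}\label{prop_main}
With this notation,
$$ \int_{\RR^n}\frac{d\mu(x)}{F\left(\frac{x+b}{2}\right)}\le\frac1m . $$
\end{proposition}

We need two lemmas. The first is the log-concave case of Anderson's inequality.

\begin{lemma}\label{lem_anderson}
Let $g,k:\RR^n\to[0,\infty)$ be even and log-concave, with $g$ integrable and $k$ bounded. Then for any $z\in\RR^n$,
$$ \int g(y)\,k(z-y)\,dy\le\int g(y)\,k(y)\,dy . $$
\end{lemma}

\textbf{Proof:} The function $H=g*k$ is even, and it is log-concave by Pr\'ekopa's theorem. Hence $H(z)=\sqrt{H(z)H(-z)}\le H(0)$. \qed

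Let $X'$ be an independent copy of $X$, and put
$$ Z=\frac{X+X'}{2},\qquad\qquad Y=\frac{X-X'}{2}. $$
If $\rho$ is the density of $\mu$, then the density of $(Z,Y)$ at the point $(z,y)$ is
\begin{equation}\label{eq_gz}
g_z(y)=2^n\rho(z+y)\rho(z-y).
\end{equation}
For each $z$ this is an integrable, log-concave function of $y$. It is also an even function of $y$, whether or not $\rho$ is even.

\begin{lemma}\label{lem_exchange}
For any Borel function $h:\RR^n\to[0,\infty]$,
$$ \EE\left[h(Z)\,e^{-\vphi(X')}\right]\le\EE\left[h(Z)\,e^{-\vphi(Y)}\right]. $$
\end{lemma}

\textbf{Proof:} Since $X'=Z-Y$, the two sides are respectively
$$ \int h(z)\left[\int g_z(y)\,e^{-\vphi(z-y)}\,dy\right]dz\qquad\text{and}\qquad\int h(z)\left[\int g_z(y)\,e^{-\vphi(y)}\,dy\right]dz . $$
Compare the inner integrals by Lemma \ref{lem_anderson}, with $g=g_z$ and $k=e^{-\vphi}$. \qed

\textbf{Proof of Proposition \ref{prop_main}:} The function $F$ is the convolution of $\rho$ with the bounded, log-concave function $e^{-\vphi(\cdot/2)}$. It is therefore continuous and log-concave. Consequently
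$$ h=1/F=e^{-\log F} $$
is a lower semi-continuous, convex function with values in $[1,\infty]$. We estimate the two sides in Lemma \ref{lem_exchange} for this $h$.

For the left-hand side, fix the value of $X$ and apply Jensen's inequality in the variable $X'$, with respect to the probability measure $e^{-\vphi}d\mu/m$. The barycenter of this measure is $b$, so
\begin{equation}\label{eq_left}
\EE\left[h(Z)\,e^{-\vphi(X')}\right]\ge m\int h\left(\frac{x+b}{2}\right)d\mu(x).
\end{equation}
For the right-hand side, convexity gives $h(Z)\le (h(X)+h(X'))/2$. As $\vphi$ is even, $\vphi(Y)$ does not change when $X$ and $X'$ are interchanged. Thus, by Tonelli's theorem,
\begin{equation}\label{eq_right}
\EE\left[h(Z)\,e^{-\vphi(Y)}\right]\le\EE\left[h(X')\,e^{-\vphi\left(\frac{X-X'}{2}\right)}\right]=\int h(y)F(y)\,d\mu(y)\le 1 .
\end{equation}
The proposition follows from (\ref{eq_left}), (\ref{eq_right}) and Lemma \ref{lem_exchange}. \qed

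\textbf{Proof of Theorem \ref{thm_translates}:} Let $\vphi$ equal $0$ on $K$ and $+\infty$ outside $K$. Then $m=\mu(K)$ and $F(y)=\mu(y+2K)$. The point $b$ belongs to $K$ because $K$ is closed and convex. Now apply Proposition \ref{prop_main}. \qed

\begin{remark}\label{rem_sharp}
{\rm Let $\rho(x)$ be proportional to $e^{-|x|}$, let $K=\eps B^n$ and fix $\lambda>0$. As $\eps\to0$, the ratio $\mu(K)/\mu(x/2+\lambda K)$ tends to $\lambda^{-n}e^{|x|/2}$. The $\mu$-integral of this limit is $(2/\lambda)^n$. By Fatou's lemma, the set $2K$ in (\ref{eq_translates}) cannot be replaced by $\lambda K$ with $\lambda<2$, and the right-hand side cannot be multiplied by a constant smaller than one.}
\end{remark}

\textbf{Proof of Theorem \ref{thm_main}:} Let $K=\{x\,;\,\|x\|\le r\}$. We may assume that $\mu(K)>0$, since otherwise (\ref{eq_tail}) is trivial. Fix $x\in\RR^n$ and set $y=(x+b)/2$. As $\|b\|\le r$,
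$$ \|y\|-2r\ge\frac{\|x\|-5r}{2}. $$
By the Hahn--Banach theorem there is $t$ with $\|t\|_*\le1$ and $t\cdot y=\|y\|$. This functional is at least $\|y\|-2r$ on the set $y+2K$. Therefore
\begin{equation}\label{eq_halfspace}
\mu\left(\frac{x+b}{2}+2K\right)\le\sup_{\|t\|_*\le1}\PP\left(t\cdot X\ge\frac{\|x\|-5r}{2}\right).
\end{equation}
When $\|x\|\ge5r+2u$, the right-hand side of (\ref{eq_halfspace}) is at most that of (\ref{eq_tail}). Restricting the integral in (\ref{eq_translates}) to such $x$, we obtain (\ref{eq_tail}).

Next, by Markov's inequality, the right-hand side of (\ref{eq_halfspace}) is at most $\left(2\sigma_p/(\|x\|-5r)\right)^p$ whenever $\|x\|>5r$. Inserting this into (\ref{eq_translates}) gives
$$ \EE\left(\|X\|-5r\right)_+^p\le\frac{(2\sigma_p)^p}{\mu(K)}, $$
where $s_+=\max\{s,0\}$. By the triangle inequality in $L^p$,
$$ \left(\EE\|X\|^p\right)^{1/p}\le 5r+\frac{2\,\sigma_p}{\PP(\|X\|\le r)^{1/p}} . $$
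Unless the seminorm vanishes identically, we may take $r=2\,\EE\|X\|>0$. Then $\PP(\|X\|\le r)\ge1/2$, and (\ref{eq_moments}) follows. \qed

By adding a small independent Gaussian vector and passing to the limit, one sees that (\ref{eq_moments}) also holds for log-concave vectors that have no density.

\section{The Cram\'er transform}

We now compare the function $F$ from (\ref{eq_notation}) with the Cram\'er transform $\Lambda^*$, from above and from below. For $p>0$ denote
$$ \Omega_p=\left\{a\in\RR^n\,;\,\Lambda^*(a)\le p\right\}. $$
This is a convex set, and it is compact because $\Lambda$ is finite near the origin. The upper estimate for $F$ is the classical Chernoff bound, in the following form.

\begin{lemma}\label{lem_chernoff}
For any convex function $\psi:\RR^n\to[0,\infty]$,
$$ -\log\int e^{-\psi}\,d\mu\ \ge\ \inf_{a\in\RR^n}\left[\Lambda^*(a)+\psi(a)\right]. $$
\end{lemma}

\textbf{Proof:} Let $I=\int e^{-\psi}d\mu$, which we may assume to be positive. Let $a$ be the barycenter of the probability measure $d\eta=e^{-\psi}d\mu/I$. Jensen's inequality shows that for every $t$,
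$$ e^{\Lambda(t)}\ge I\int e^{t\cdot x+\psi(x)}\,d\eta(x)\ge I\,e^{t\cdot a+\psi(a)} . $$
Taking logarithms and optimizing over $t$, we get $-\log I\ge\Lambda^*(a)+\psi(a)$. \qed

\begin{theorem}\label{thm_cramer}
Let $\vphi,m,b$ and $F$ be as in (\ref{eq_notation}), and define
$$ \widetilde\vphi(x)=\inf_{y\in\RR^n}\left[\vphi\left(\frac y4\right)+\Lambda^*\left(\frac{x-y}{2}\right)\right]. $$
Then
\begin{equation}\label{eq_tau}
\int e^{\widetilde\vphi(x+b)}\,d\mu(x)\cdot\int e^{-\vphi}\,d\mu\le1 .
\end{equation}
Furthermore, for every $a\in\RR^n$,
\begin{equation}\label{eq_shiftF}
F\left(\frac{a+b}{2}\right)\ge m\,e^{-\Lambda^*(a)} .
\end{equation}
\end{theorem}

\textbf{Proof:} Since $\vphi$ is even, Lemma \ref{lem_chernoff} gives
$$ -\log F\left(\frac w2\right)\ge\inf_{a}\left[\Lambda^*(a)+\vphi\left(\frac{w-2a}{4}\right)\right]=\widetilde\vphi(w)\qquad\qquad(w\in\RR^n). $$
Hence (\ref{eq_tau}) follows from Proposition \ref{prop_main}.

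For (\ref{eq_shiftF}), consider $\Psi(x)=-\log F((x+b)/2)$. This function is convex and lower semi-continuous, so it is the supremum of its affine minorants. Let $\ell(x)=t\cdot x+s$ be one of them. Proposition \ref{prop_main} yields
$$ e^{s+\Lambda(t)}=\int e^{\ell}\,d\mu\le\int e^{\Psi}\,d\mu\le\frac1m . $$
Consequently $\ell(a)\le t\cdot a-\Lambda(t)-\log m\le\Lambda^*(a)-\log m$. Taking the supremum over $\ell$ proves (\ref{eq_shiftF}). \qed

When $\mu$ is even, (\ref{eq_tau}) is Maurey's property $(\tau)$ from \cite{Mau}, for even convex functions and the cost $\Lambda^*(\cdot/2)$, except that $\vphi(y)$ is replaced by $\vphi(y/4)$ inside the infimum. For sets it reads as follows.

\begin{corollary}\label{cor_sets}
Let $K$ and $b$ be as in Theorem \ref{thm_translates}. Then for any $p>0$,
\begin{equation}\label{eq_conc}
\mu(K)\cdot\mu\left(\RR^n\setminus(5K+2\Omega_p)\right)\le e^{-p},
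\end{equation}
and if $\mu$ is even then $5K$ may be replaced by $4K$. Moreover, for any $a\in\RR^n$,
\begin{equation}\label{eq_shift}
\mu\left(\frac{a+b}{2}+2K\right)\ge\mu(K)\,e^{-\Lambda^*(a)} .
\end{equation}
\end{corollary}

\textbf{Proof:} Apply Theorem \ref{thm_cramer} to the function that equals $0$ on $K$ and $+\infty$ elsewhere. Then (\ref{eq_shift}) is (\ref{eq_shiftF}). If $\widetilde\vphi(x+b)<p$, then $x+b\in4K+2\Omega_p$. Since $-b\in K$, with $b=0$ in the even case, (\ref{eq_conc}) follows from (\ref{eq_tau}) and Markov's inequality. \qed

Inequality (\ref{eq_shift}) is a log-concave counterpart of the bound $\gamma(a+K)\ge\gamma(K)e^{-|a|^2/2}$ for the standard Gaussian measure $\gamma$. Some dilation of $K$ is unavoidable. For the density $e^{-|x|}/2$ on the line, the ratio $\mu(a+K)/\mu(K)$ tends to $e^{-|a|}$ as $K$ shrinks to the origin, whereas $\Lambda^*(a)\le a^2/4$.

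\begin{remark}
{\rm Suppose that $\mu$ is supported on a closed unit cube $Q$ and satisfies the assumptions of \cite[Theorem 1.2]{K} with parameter $R$. Translate $\mu$ so that its barycenter is the origin. By \cite[Theorem 4.2]{K}, the barycenter $a$ of any probability measure $\nu$ satisfies $|a|^2\le(40/9)R^2D(\nu\,\|\,\mu)$. Applied to the exponential tilts of $\mu$, this gives $\Lambda(t)\le(10/9)R^2|t|^2$. Also $\Lambda^*=\infty$ outside $Q$. Hence (\ref{eq_conc}) holds with $\Omega_p$ replaced by
$$ Q\cap 3R\sqrt p\,B^n . $$
Thus, at the price of dilating the symmetric convex set $K$, the Euclidean ball in the concentration inequality of \cite{K} may be intersected with a multiple of the cube.}
\end{remark}

\section{Covering numbers}\label{sec_cover}

Once (\ref{eq_shift}) is available, covering estimates follow by the volumetric argument that Talagrand used for the Gaussian dual Sudakov inequality, see \cite[Section 3.3]{LT}.

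\begin{proposition}\label{prop_cover}
For any symmetric convex set $K$ and any $p>0$,
$$ N(\Omega_p,8K)\le e^p/\mu(K). $$
\end{proposition}

\textbf{Proof:} We may assume that $\mu(K)>0$. Suppose that $a_1,\ldots,a_N\in\Omega_p$ satisfy $a_i-a_j\notin8K$ for $i\ne j$. Then the sets $(a_i+b)/2+2K$ are disjoint, and by (\ref{eq_shift}) each has measure at least $\mu(K)e^{-p}$. Hence $N\le e^p/\mu(K)$. For a maximal family of this kind, the sets $a_i+8K$ cover $\Omega_p$. \qed

The next lemma is a variant of an inclusion from \cite{LW}.

\begin{lemma}\label{lem_Zp}
If $\mu$ is even and $p\ge1$, then $Z_p\subseteq2\Omega_p$.
\end{lemma}

\textbf{Proof:} It suffices to show that $|t|_p/2-\Lambda(t)\le p$ for all $t$. Since $\Lambda\ge0$, this is clear when $|t|_p\le2p$. Otherwise put $\theta=2p/|t|_p<1$. As $\mu$ is even and $e^s\ge(es/p)^p$ for $s\ge0$,
$$ e^{\Lambda(\theta t)}\ge\frac12\,\EE e^{|\theta t\cdot X|}\ge\frac12\left(\frac ep\right)^p|\theta t|_p^p=\frac{(2e)^p}{2}\ge e^p . $$
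The function $\Lambda$ is convex and vanishes at the origin, so $\Lambda(t)\ge\Lambda(\theta t)/\theta\ge|t|_p/2$. \qed

\textbf{Proof of Corollary \ref{cor_dual}:} By Lemma \ref{lem_Zp} and Proposition \ref{prop_cover},
$$ N(Z_p,16K)\le N(\Omega_p,8K)\le e^p/\mu(K). $$
For the second assertion take $K=2\,\EE\|X\|\cdot B$, which has measure at least $1/2$. \qed

Proposition \ref{prop_cover} has a converse. Together they extend to even log-concave measures the relation between small-ball probabilities and metric entropy that Kuelbs and Li \cite{KL} found in the Gaussian case.

\begin{corollary}
Assume that $\mu$ is even. Let $K$ be a symmetric convex set with $\mu(K)>0$, and set $p=\log(2/\mu(K))$. Then
$$ N(\Omega_p,8K)\le\frac{2}{\mu(K)^2}\qquad\text{and}\qquad N\left(\Omega_p,\frac K2\right)\ge\frac{1}{2\mu(5K)} . $$
\end{corollary}

\textbf{Proof:} The first bound is Proposition \ref{prop_cover}. By Corollary \ref{cor_sets}, the set $4K+2\Omega_p$ has measure at least $1/2$. It is covered by $N(\Omega_p,K/2)$ translates of $5K$, and by Lemma \ref{lem_anderson} each of them has measure at most $\mu(5K)$. \qed

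We turn to the primal problem. The Sudakov minoration conjecture \cite{L14} asks whether, for even $\mu$, every set of $e^p$ vectors at mutual distances at least $A$ in the norm $|\cdot|_p$ satisfies $\EE\max_t t\cdot X\ge cA$. We first treat sets that are separated from convex hulls. The passage from the dual to the primal estimate follows Artstein, V.~Milman, Szarek and Tomczak-Jaegermann \cite{AMST}.

\begin{proposition}\label{prop_convexified}
Assume that $\mu$ is even, and let $p\ge1$ and $A>0$. Let $t_1,\ldots,t_N\in\RR^n$ be such that, for each $j\ge2$, the $|\cdot|_p$-distance from $t_j$ to the convex hull of $t_1,\ldots,t_{j-1}$ is at least $A$. If $N>5e^{2p}$, then
$$ \EE\max_j|t_j\cdot X|>A/128 . $$
\end{proposition}

\textbf{Proof:} Consider the seminorm $\|x\|=\max_j|t_j\cdot x|$, and suppose that $\EE\|X\|\le A/128$. Then $K=\{x\,;\,\|x\|\le A/64\}$ has measure at least $1/2$. By Corollary \ref{cor_dual}, the body $Z_p$ is covered by at most $2e^p$ sets of $\|\cdot\|$-diameter at most $A/2$. For $a\in Z_p$ these sets cover the segment $[-a,a]$, whence $\|a\|\le e^pA/2$.

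The body $Z_p$ is the unit ball of the norm dual to $|\cdot|_p$. By the separation theorem, for each $j\ge2$ there is $a_j\in Z_p$ with
$$ (t_j-t_i)\cdot a_j\ge A\qquad\qquad(i<j). $$
The numbers $c_j=t_j\cdot a_j$ lie in an interval of length $e^pA$. If $2\le i<j$ and $a_i,a_j$ belong to the same set of the covering, then
$$ c_j\ge t_i\cdot a_j+A\ge c_i-\|a_i-a_j\|+A\ge c_i+A/2 . $$
So each set of the covering contains $a_j$ for at most $1+2e^p$ indices $j$. We conclude that $N\le1+2e^p(1+2e^p)\le5e^{2p}$, a contradiction. \qed

\begin{corollary}
Assume that $\mu$ is even, and let $p\ge1$. Let $S\subset\RR^n$ be a finite set with at least $e^{Cp^2}$ elements, such that $|s-t|_p\ge A$ for all distinct $s,t\in S$. Then
$$ \EE\max_{t\in S}\,t\cdot X\ge cA . $$
\end{corollary}

\textbf{Proof:} Put $\omega=\EE\max_{s,t\in S}(s-t)\cdot X=2\,\EE\max_{t\in S}t\cdot X$ and $R=512\,\omega$. We claim that for $q=1,2,4,\ldots$ the set $S$ is a union of at most $\exp(C_1q^2)$ pieces of $|\cdot|_q$-diameter at most $R$. The corollary follows by taking $q\in[p,2p)$ and $C>4C_1$, since then some piece contains two points, and so $A\le R$.

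For $q=1$ one piece suffices. Let $q\ge2$, and let $S'$ be one of the pieces obtained for $q/2$. By Borell's lemma \cite{B} we have $|\cdot|_q\le C_0|\cdot|_{q/2}$, so the $|\cdot|_q$-diameter of $S'$ is at most $C_0R$. Select points $t_1,\ldots,t_N\in S'$, for as long as possible, each at $|\cdot|_q$-distance at least $R/4$ from the convex hull of its predecessors. Proposition \ref{prop_convexified}, applied to the vectors $t_j-t_1$, shows that $N\le5e^{2q}$.

Every point of $S'$ is within $R/4$ of some convex combination $\bar t$ of the $t_j$. We approximate $\bar t$ by Maurey's empirical method. Let $s_1,\ldots,s_L$ be independent random elements of $\{t_1,\ldots,t_N\}$ with mean $\bar t$. The type $2$ constant of $L^q$ is at most $\sqrt q$. Hence, by symmetrization,
$$ \EE\left|\frac1L\sum_{i=1}^Ls_i-\bar t\,\right|_q\le2\sqrt{\frac qL}\cdot C_0R\le\frac R4\qquad\text{for}\quad L=\lceil64C_0^2q\rceil . $$
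Thus $S'$ is covered by $N^L\le\exp(C_2q^2)$ balls of radius $R/2$. The claim follows by induction, with $C_1=2C_2$. \qed

\section{An approach by transportation of measure}

In this section we prove Theorem \ref{thm_transport}. The role of Lemma \ref{lem_anderson} is now played by the displacement convexity of entropy. Besides the chain rule for relative entropy, we use three standard facts.

\begin{enumerate}
\item[(a)] If a probability measure $\eta$ has barycenter $a$, then $\Lambda^*(a)\le D(\eta\,\|\,\mu)$. This is the variational inequality $\int t\cdot x\,d\eta\le\Lambda(t)+D(\eta\,\|\,\mu)$.

\item[(b)] Let $\kappa$ be a log-concave probability measure. Let $\eta_0,\eta_1$ have finite second moments, and let $(W_0,W_1)$ be an optimal coupling of them for the quadratic cost. Then the law $\eta$ of $(W_0+W_1)/2$ satisfies
$$ D(\eta\,\|\,\kappa)\le\frac12\left[D(\eta_0\,\|\,\kappa)+D(\eta_1\,\|\,\kappa)\right]. $$
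See McCann \cite{Mc} and \cite[Section 9.4]{AGS}.

\item[(c)] If two probability measures depend measurably on a parameter, then an optimal coupling of them may be chosen to depend measurably on it \cite[Corollary 5.22]{V}.
\end{enumerate}

\textbf{Proof of Theorem \ref{thm_transport}:} We use the coordinates $z=(x+x')/2$ and $y=(x-x')/2$ on $\RR^n\times\RR^n$. In these coordinates, disintegrate
$$ \mu\otimes\mu=\alpha(dz)\,\kappa_z(dy),\qquad\qquad\nu\otimes\mu=\beta(dz)\,\pi_z(dy). $$
By (\ref{eq_gz}), the measures $\kappa_z$ are even and log-concave. The chain rule gives
\begin{equation}\label{eq_chain}
D(\nu\,\|\,\mu)=D(\beta\,\|\,\alpha)+\int D(\pi_z\,\|\,\kappa_z)\,d\beta(z).
\end{equation}
For $\beta$-almost every $z$, the measure $\pi_z$ has a finite second moment. Its reflection $\check\pi_z$ through the origin has the same entropy relative to $\kappa_z$ as $\pi_z$ does.

By (c), we may construct random vectors $Z,Y_1,Y_2$ such that $Z$ has law $\beta$ and, given $Z=z$, the pair $(Y_1,-Y_2)$ is an optimal coupling of $\pi_z$ and $\check\pi_z$. Set
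$$ V=Z+Y_1,\qquad X_1=Z-Y_1,\qquad X_2=Z-Y_2 . $$
Then $(V,X_1)$ has law $\nu\otimes\mu$, and $X_2$ has law $\mu$. Next, put
$$ U=Z+\frac{Y_1-Y_2}{2},\qquad\qquad U'=Z-\frac{Y_1-Y_2}{2}. $$
According to (b), given $Z=z$, the entropy of $(Y_1-Y_2)/2$ relative to $\kappa_z$ is at most $D(\pi_z\,\|\,\kappa_z)$. Comparing with (\ref{eq_chain}), we see that the law of $(U,U')$ has entropy at most $D(\nu\,\|\,\mu)$ relative to $\mu\otimes\mu$. Let
$$ A=\EE[U\,|\,U'],\qquad\qquad A'=\EE[U'\,|\,U]. $$
We apply the chain rule again, conditioning on $U'$ or on $U$. Together with (a), it yields
\begin{equation}\label{eq_AA}
\EE\Lambda^*(A)\le D(\nu\,\|\,\mu)\qquad\text{and}\qquad\EE\Lambda^*(A')\le D(\nu\,\|\,\mu).
\end{equation}

The point of the construction is that $U-U'$ equals $\Delta=X_2-X_1$, a difference of two vectors with law $\mu$. Hence
$$ U=A'+\EE[\Delta\,|\,U],\qquad\qquad U'=A-\EE[\Delta\,|\,U'] . $$
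We add these identities and take the conditional expectation given $V$. Since $U+U'=V+X_1$ and $\EE[X_1\,|\,V]=0$, we find that
$$ V=\EE[A+A'\,|\,V]+T(V),\qquad\text{where}\quad T(V)=\EE\Big[\,\EE[\Delta\,|\,U]-\EE[\Delta\,|\,U']\ \Big|\ V\Big]. $$
This defines the Borel map $T$. Inequality (\ref{eq_cost}) follows from (\ref{eq_AA}) by the convexity of $\Lambda^*$ and Jensen's inequality. Finally, $T(V)/4$ is the average of four iterated conditional expectations, one for each of the vectors $X_2,-X_1,-X_2,X_1$. All four vectors have law $\mu$, as $\mu$ is even. Another application of Jensen's inequality gives (\ref{eq_order}). \qed

\end{document}
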